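# On the polynomial functoriality of Grothendieck–Witt theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Grothendieck–Witt space of Poincaré ∞-categories is functorial, in a unique way, in polynomial functors which respect forms. This is the hermitian counterpart of a theorem of Barwick, Glasman, Mathew and Nikolaus. It holds for all Poincaré structures and does not require 2 to be invertible.

The method is to replace a Poincaré structure by its diagram of cross-effects over a category of surjections, which turns the linearity of a morphism into a property. A cubical form of algebraic surgery then settles the problem on path components, and a universal property of the Grothendieck–Witt space lifts the solution to spaces. As applications, we construct λ-operations on the higher Grothendieck–Witt groups of all schemes, and we solve the homotopy limit problem for perfect schemes of characteristic 2.

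## 1. Introduction

Many useful maps in algebraic K-theory come from functors which are not additive. Exterior powers give the λ-operations, and twisted tensor powers give norms. Dold [Do] and Joukhovitski [Jo] showed that every polynomial functor acts on $K_0$. Barwick–Glasman–Mathew–Nikolaus [BGMN] lifted this to a coherent action on the K-theory spaces of stable ∞-categories.

In hermitian K-theory, such maps have so far been built one at a time. Zibrowius [Zi] and Fasel–Haution [FH] proved that $\mathrm{GW}_0$ is a λ-ring, the latter for $\mathbb Z[\frac12]$-schemes with an ample family of line bundles. Stable Adams operations over $\mathbb Z[\frac12]$ are constructed in [FH] and [BHo], unstable operations on symplectic K-theory are studied in [Za], and Shin [Sh] constructs norms on very effective hermitian K-theory. The general theory of Calmès et al. [I–IV] removes all hypotheses on 2, but it is functorial only in exact functors. To our knowledge, the hermitian analogue of [BGMN] has remained open even when 2 is invertible.

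The purpose of this paper is to prove it. Write $\mathrm{Cat}^{\mathrm p}$ for the category of Poincaré categories, $\mathrm{Pn}$ for the space of Poincaré objects, and $\mathcal{GW}$ for the Grothendieck–Witt space.

**Main Theorem.** *There is a category $\mathrm{Cat}^{\mathrm{pp}}$ of Poincaré categories and polynomial Poincaré functors, whose exact morphisms are precisely those of $\mathrm{Cat}^{\mathrm p}$, and on which $\mathrm{Pn}$ is a functor. The functor $\mathcal{GW}$, together with the map $\mathrm{Pn}\to\mathcal{GW}$, extends uniquely from $\mathrm{Cat}^{\mathrm p}$ to $\mathrm{Cat}^{\mathrm{pp}}$.*

The extension has the following features.

- (Degree) A functor of degree at most $d$ induces a polynomial map of degree at most $d$. Its deviations are induced by the cross-effects of the functor.
- (Relations) The homotopy class of $\mathcal{GW}(F)$ depends only on the class of $F$ in a Grothendieck–Witt group of functors.
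- (K-theory) The forgetful map to K-theory is compatible with the functoriality of [BGMN].
- (Norms) Polynomial symmetric monoidal functors between rigid stable categories act coherently on symmetric Grothendieck–Witt spaces.

**Outline of approach.** Three things obstruct a direct translation of [BGMN]. First, a morphism of Poincaré structures is a map of spectra, whereas $q\mapsto\Lambda^kq$ is not additive. Second, polynomial functors do not preserve Lagrangians: $\Lambda^2$ of the hyperbolic plane has rank one. Third, hermitian additivity concerns fibre sequences which need not split, so it does not visibly amount to inverting a class of maps. Once these points are dealt with, we conclude by the localisation argument of [BGMN].

**Polynomial Poincaré functors.** Our construction resembles one of Barthel–Hilman–Konovalov [BHK]. They study excisive functors together with all their cross-effects, as a diagram over finite sets and surjections, and measure functors of several variables by total degree. The whole diagram then has a universal property which its individual terms lack. We consider a similar diagram for the Poincaré structure itself. Passing to infinite loop spaces is not fully faithful on quadratic functors, but it is fully faithful on their diagrams of cross-effects. This leads to:

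**Theorem A** (Proposition 2.2.4, Theorem 2.3.2). *Poincaré categories lie in a cartesian closed category of categories with forms. The exact morphisms between them are the Poincaré functors, and $\mathrm{Fun}(\mathcal A,\mathcal D)$ is a Poincaré category whenever $\mathcal D$ is.*

In degree two this point of view has precursors in [I, §7] and in the genuine dualities of Heine–Spitzweck–Verdugo [HSV]. The main theorem of [BHK] enters only in Example 3.3.2.

A *polynomial Poincaré functor* is a morphism of categories with forms which is $d$-excisive for some $d$. By performing one surgery in $d+1$ directions at once, we obtain the hermitian version of Dold's theorem.

**Theorem B** (Theorem 3.2.1). *A polynomial Poincaré functor $F\colon\mathcal C\to\mathcal D$ induces a map $\mathrm{GW}_0(\mathcal C)\to\mathrm{GW}_0(\mathcal D)$ with $[Y]\mapsto[FY]$.*

**Localisation and the main theorem.** Call a Poincaré functor a *universal equivalence* if every grouplike additive functor inverts it.

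**Theorem C** (Theorem 4.2.4). *The functor $\mathcal{GW}$ is the initial space-valued functor under $\mathrm{Pn}$ which inverts universal equivalences.*

Theorem B implies that the universal target of a degree $d$ functor respects universal equivalences. Together with Theorem C, this gives the Main Theorem.

**Two applications.** For a scheme $X$, let $\mathcal{GW}^{\mathrm s}(X)$ and $\mathcal{GW}^{\mathrm{gs}}(X)$ be its symmetric and genuine symmetric Grothendieck–Witt spaces. For affine $X$, the latter is the classical group completion of unimodular symmetric bilinear forms [HS].

**Theorem D** (Theorem 5.2.4). *Let $X$ be any scheme and $?\in\{\mathrm s,\mathrm{gs}\}$. Exterior powers induce self-maps $\lambda^k$ of $\mathcal{GW}^?(X)$, natural in $X$, which make $[T,\mathcal{GW}^?(X)]$ a λ-ring for every space $T$.*

In particular, all higher Grothendieck–Witt groups carry integral Adams operations. We apply these to Thomason's homotopy limit problem, which compares $\mathrm{GW}$ with $K^{hC_2}$. It is solved 2-adically in [BKSØ] for $\mathbb Z[\frac12]$-schemes under finiteness conditions, and in [III] for rings of integers.

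**Theorem E** (Theorem 5.3.2). *Let $X$ be any perfect $\mathbb F_2$-scheme. Then $\mathrm{GW}^{\mathrm s}_n(X)$ and $\mathrm{GW}^{\mathrm{gs}}_n(X)$ are uniquely 2-divisible for $n\ge1$, and the map of spectra $\mathrm{GW}^{\mathrm s}(X)\to K(X)^{hC_2}$ is an equivalence.*

### 1.1. Organisation

Part 1 contains the calculus: Theorem A is proved in §2 and Theorem B in §3. In Part 2 we prove Theorem C in §4, and the Main Theorem and its applications in §5.

Categories are ∞-categories, and functors out of large categories may take values in large spaces. A functor between stable categories has *degree $\le d$* if it is $d$-excisive; it need not be reduced. Degrees multiply under composition [BGMN, §2.2]. We write $P_d$ for the $d$-excisive approximation.

# Part 1. Calculus of forms

## 2. Forms and cross-effects

### 2.1. Recollections

For a symmetric functor $B$ of two variables, put $B^{\mathrm s}(X)=B(X,X)^{hC_2}$.

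**Recollections 2.1.1** (Poincaré categories, [I, §1]). Let $\mathcal C$ be small and stable. A *quadratic functor* is a reduced 2-excisive functor $Ϙ\colon\mathcal C^{\mathrm{op}}\to\mathrm{Sp}$. Its cross-effect $B_Ϙ$ is symmetric and biexact, and vanishes exactly when $Ϙ$ is exact. The functor $Ϙ\mapsto B_Ϙ$ has the fully faithful right adjoint $B\mapsto B^{\mathrm s}$.

The pair $(\mathcal C,Ϙ)$ is *Poincaré* if $B_Ϙ(X,Y)\simeq\hom(X,\mathbb DY)$ for an equivalence $\mathbb D$. A *Poincaré functor* is an exact functor $f$ with a map $Ϙ\to f^*Ϙ'$ which induces an equivalence $f\mathbb D\to\mathbb Df$. We usually omit $Ϙ$ from the notation.

**Recollections 2.1.2** (The category $\mathrm{Cat}^{\mathrm p}$, [I, §§4.1, 6, 7]).

1. It is semiadditive, complete and cocomplete. Limits and filtered colimits are computed on underlying categories and on the values of $Ϙ$.
2. It has internal homs $\mathrm{Fun}^{\mathrm{ex}}(\mathcal C,\mathcal D)$, with Poincaré structure $f\mapsto\mathrm{nat}(Ϙ_{\mathcal C},f^*Ϙ_{\mathcal D})$.
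3. The forgetful functor to stable categories has the two-sided adjoint $\mathrm{Hyp}$, and $\mathrm{Pn}\circ\mathrm{Hyp}$ is the core $\iota$.
4. Both $\mathrm{Pn}$ and the space $\mathrm{Fm}$ of all pairs $(X,q\in\Omega^\inftyϘ(X))$ are corepresentable. For $\mathrm{Fm}$, this holds on hermitian categories, and the inclusion of Poincaré categories into these has a left adjoint.

**Recollections 2.1.3** (Surgery, [I, §2], [II, §2]). The group $\mathrm{GW}_0(\mathcal C)$ is the quotient of the *monoid* $\pi_0\mathrm{Pn}(\mathcal C)$ by the relations $[M]=[\mathrm{hyp}\,L]$, for $L\to M$ a Lagrangian. In particular every class is represented by a Poincaré object. The map $\mathrm{hyp}$ induces a homomorphism $K_0\to\mathrm{GW}_0$.

A *surgery datum* on a Poincaré object $(Y,q)$ is a map $a\colon L\to Y$ with a nullhomotopy of $a^*q$. Its result is a Poincaré object $Y_a$ with underlying object $\mathrm{cofib}(L\to\mathrm{fib}(Y\to\mathbb DL))$. Surgery commutes with Poincaré functors and orthogonal sums, and $a$ is a Lagrangian exactly when $Y_a=0$. Writing $\overline Y=(Y,-q)$, we have
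$$[Y]+[\overline Y]=\mathrm{hyp}[Y],\qquad [Y]=[Y_a]+\mathrm{hyp}[L].\tag{1}$$
The second formula follows from the first because $\mathrm{fib}(Y\to\mathbb DL)$ is a Lagrangian of $Y\oplus\overline{Y_a}$.

### 2.2. Categories with forms

**Construction 2.2.1.** Let $\mathrm{Epi}_2$ be the category of sets with one or two elements and surjections. For a category $\mathcal A$, let $E\mathcal A\to\mathrm{Epi}_2$ be the cartesian fibration classified by $I\mapsto\mathcal A^I$. A morphism $(X_j)_{j\in I'}\to(Y_i)_{i\in I}$ is a surjection $f\colon I'\to I$ with maps $X_j\to Y_{f(j)}$.

The two-element families form a sieve $(\mathcal A\times\mathcal A)_{hC_2}$ with complement $\mathcal A$. Hence a presheaf $H$ of spaces or spectra on $E\mathcal A$ amounts to a presheaf $H_1$ on $\mathcal A$, a symmetric presheaf $H_2$ on $\mathcal A\times\mathcal A$, and a map $H_1\to H_2^{\mathrm s}$. Accordingly,
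$$\mathrm{Map}(H,H')\simeq\mathrm{Map}(H_2,H_2')^{hC_2}\times_{\mathrm{Map}(H_1,H_2'^{\,\mathrm s})}\mathrm{Map}(H_1,H_1').\tag{2}$$

Pairs $(\mathcal A,H)$, with $\mathcal A$ small and $H$ space-valued, form a category which is cartesian over $\mathrm{Cat}$. A morphism is a functor $F$ with a map $H\to F^*H'$.

**Definition 2.2.2.** A pairing $b\in H_2(X,Y)$ is *perfect* if the induced map $\mathrm{Map}(-,X)\to H_2(-,Y)$ is an equivalence. We call $(\mathcal A,H)$ a *category with forms* if every $Y$ admits a perfect pairing and the flip of a perfect pairing is perfect. A *form functor* is a morphism of pairs which preserves perfect pairings. The resulting category is $\mathrm{Cat}^{\mathrm{fm}}$.

In a category with forms we have $H_2(X,Y)\simeq\mathrm{Map}(X,\mathbb DY)$ for a duality $\mathbb D$. A form functor out of the terminal object $*$ is an object $X$ with a point of $H_1(X)$ whose pairing is perfect. We call this a *Poincaré object* and put $\mathrm{Pn}=\mathrm{Map}(*,-)$.

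**Example 2.2.3.** An ordinary category with duality has forms $H_2(X,Y)=\mathrm{Hom}(X,\mathbb DY)$ and $H_1=H_2^{\mathrm s}$. This includes posets with an order-reversing involution. A rigid symmetric monoidal category has forms $H_2(X,Y)=\mathrm{Map}(X\otimes Y,\mathbf 1)$ and $H_1=H_2^{\mathrm s}$, and every symmetric monoidal functor is then a form functor.

**Proposition 2.2.4.** *The category $\mathrm{Cat}^{\mathrm{fm}}$ is cartesian closed. The exponential from $(\mathcal A,H)$ to $(\mathcal B,H')$ is $\mathrm{Fun}(\mathcal A,\mathcal B)$, with duality $G\mapsto\mathbb DG\mathbb D$ and forms*
$$[H,H']_1(F)=\mathrm{Map}(H,F^*H'),\qquad[H,H']_2(F,G)=\mathrm{Map}\big(H_2,H_2'(F-,G-)\big).$$

*Proof.* We first work with arbitrary pairs. The product of $(\mathcal T,N)$ and $(\mathcal A,H)$ is $(\mathcal T\times\mathcal A,N\times H)$. The functor $N\mapsto N\times H$ preserves colimits, so it has a right adjoint. Given $G\colon\mathcal T\times\mathcal A\to\mathcal B$, we evaluate this adjoint on $G^*H'$ by letting $N$ be represented by a family $(t_i)_{i\in I}$.

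An element of $N\times H$ then consists of a surjection $f\colon I'\to I$, maps $t'_j\to t_{f(j)}$, a family $X\in\mathcal A^{I'}$ and a point $h\in H(X)$. The elements for which the maps $t'_j\to t_{f(j)}$ are invertible form a reflective, hence cofinal, subcategory. So the value is
$$\lim_{(f,X,h)}H'\big((G(t_{f(j)},X_j))_{j\in I'}\big).\tag{3}$$
This is compatible with restriction in $\mathcal T$. It is therefore pulled back from the case $\mathcal T=\mathrm{Fun}(\mathcal A,\mathcal B)$, where it defines the exponential $[H,H']$. Taking $|I|=1,2$ gives the stated formulas.

For categories with forms, the Yoneda lemma gives $[H,H']_2(F,G)\simeq\mathrm{Map}(F,\mathbb DG\mathbb D)$. Thus a pairing of $F$ and $G$ is perfect exactly when it carries perfect pairings in $\mathcal A$ to perfect pairings in $\mathcal B$. This condition is symmetric, so the exponential is a category with forms. A pairing in a product is perfect exactly when both components are. Hence $\mathcal T\times\mathcal A\to\mathcal B$ is a form functor if and only if its adjoint is. ∎

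### 2.3. A recognition principle for Poincaré functors

Let $\mathcal C$ be stable. Call a presheaf of spectra $H$ on $E\mathcal C$ *quadratic* if $H_2$ is biexact and
$$\Phi_H:=\mathrm{fib}(H_1\to H_2^{\mathrm s})$$
is exact. Equivalently, $H_1$ is quadratic and the adjoint map $B_{H_1}\to H_2$ is an equivalence. So by Recollections 2.1.1, $H\mapsto H_1$ is an equivalence from quadratic presheaves to quadratic functors, natural in $\mathcal C$. Its inverse sends $Ϙ$ to its diagram of cross-effects $\underline Ϙ$.

We obtain a functor $\mathrm{Cat}^{\mathrm p}\to\mathrm{Cat}^{\mathrm{fm}}$ sending $(\mathcal C,Ϙ)$ to $(\mathcal C,\Omega^\infty\underline Ϙ)$, and it is compatible with $\mathrm{Pn}$. We write $\Phi_{\mathcal C}$ for $\Phi_{\underline Ϙ}$. A Poincaré functor is an equivalence as soon as it is one on underlying categories and on $\Phi$.

**Lemma 2.3.1.** *The functor $\Omega^\infty$ is fully faithful on quadratic presheaves.*

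*Proof.* It is fully faithful on exact functors [HA, 1.4.2.23], hence on biexact ones. By (2), it remains to compare the spaces of lifts of a given map $H_1\to H_2'^{\,\mathrm s}$ to $H_1'$.

Put $\Psi=\Sigma\Phi_{H'}$, so that $H_1'$ is the fibre of a map $H_2'^{\,\mathrm s}\to\Psi$. Both before and after applying $\Omega^\infty$, a lift is a nullhomotopy of the composite to $\Psi$. It thus suffices to show that
$$\mathrm{Map}(H_1,\Psi)\longrightarrow\mathrm{Map}(\Omega^\infty H_1,\Omega^\infty\Psi)$$
is an equivalence. Both targets are excisive, so we may apply $P_1$ to both sources. Now $\Omega^\infty$ commutes with $P_1$, since it preserves finite limits and sequential colimits. As $P_1H_1$ is exact, we are back in the exact case. ∎

The cross-effects cannot be dropped here. For $\Lambda$ exact, the map $\Omega^\infty\Lambda\to\Omega^\infty(\Lambda\otimes\Lambda)^{hC_2}$ given by $x\mapsto x\otimes x$ is not additive in general.

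**Theorem 2.3.2.** *Let $\mathcal C,\mathcal D$ be Poincaré categories and $(\mathcal A,H)$ a category with forms.*

1. *The space of Poincaré functors $\mathcal C\to\mathcal D$ is the space of those form functors whose underlying functor is exact.*
2. *The exponential $\mathrm{Fun}(\mathcal A,\mathcal D)$ is a Poincaré category, with*
$$\Phi(F)\simeq\mathrm{nat}(\Sigma^\infty_+H_1,F^*\Phi_{\mathcal D}).\tag{4}$$
3. *The exact functors in $\mathrm{Fun}(\mathcal C,\mathcal D)$ form the Poincaré category $\mathrm{Fun}^{\mathrm{ex}}(\mathcal C,\mathcal D)$.*

*Proof.* Part 1 is Lemma 2.3.1. For part 2, formula (3) with $H'=\underline Ϙ_{\mathcal D}$ defines a presheaf of spectra whose infinite loop space is the exponential. Its second level is a limit of biexact functors. By (2), its $\Phi$ is given by (4), which is exact in $F$. The presheaf is therefore quadratic, and it is Poincaré by Proposition 2.2.4. Part 3 follows by applying Lemma 2.3.1 to all shifts of $Ϙ_{\mathcal D}$. ∎

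## 3. Polynomial Poincaré functors

### 3.1. Functor categories and cross-effects

**Definition 3.1.1.** A *polynomial Poincaré functor* is a form functor between Poincaré categories whose underlying functor has finite degree. These are the morphisms of $\mathrm{Cat}^{\mathrm{pp}}\subseteq\mathrm{Cat}^{\mathrm{fm}}$.

By Theorem 2.3.2, $\mathrm{Cat}^{\mathrm p}$ is a wide subcategory of $\mathrm{Cat}^{\mathrm{pp}}$ with the same finite products. By Example 2.2.3, polynomial symmetric monoidal functors between rigid stable categories are polynomial Poincaré functors for the structures $Ϙ^{\mathrm s}(X)=\hom(X\otimes X,\mathbf 1)^{hC_2}$. The finite étale norms of [BH] are of this kind.

**Construction 3.1.2.** The functors of degree $\le d$ form a stable subcategory
$$\mathrm{Fun}_{\le d}(\mathcal C,\mathcal D)\subseteq\mathrm{Fun}(\mathcal C,\mathcal D).$$
It is closed under duality, since excision is a self-dual condition in stable categories. So it is a Poincaré category, and its Poincaré objects are the polynomial Poincaré functors of degree $\le d$.

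By cartesian closedness, composition and evaluation are form functors. In particular:

1. Pre- and postcomposition with a Poincaré functor are Poincaré functors.
2. If $F\colon\mathcal C\to\mathcal D$ has degree $\le d$, so does $F\circ-\colon\mathrm{Fun}^{\mathrm{ex}}(\mathcal C,\mathcal C)\to\mathrm{Fun}_{\le d}(\mathcal C,\mathcal D)$.
3. Evaluation $\mathrm{Fun}_{\le d}(\mathcal C,\mathcal D)\times\mathcal C\to\mathcal D$ has total degree $\le d+1$, by [HA, 6.1.3.4].

The functors on $\mathcal C^r$ which have total degree $\le d$ and are reduced in each variable are the subdiagonal functors of [BHK]. They are the natural home for cross-effects in the presence of forms too.

**Proposition 3.1.3.** *Let $F\colon\mathcal C\to\mathcal D$ be a polynomial Poincaré functor of degree $\le d$. Its cross-effects $\mathrm{cr}_rF\colon\mathcal C^r\to\mathcal D$, with $\mathrm{cr}_0F=F(0)$, are polynomial Poincaré functors of degree $\le d$, and there is an orthogonal decomposition*
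$$F(X_1\oplus\dots\oplus X_r)\simeq\bigoplus_{S\subseteq\{1,\dots,r\}}\mathrm{cr}_{|S|}F\big((X_i)_{i\in S}\big).$$

*Proof.* The stable category $\mathrm{Fun}_{\le d}(\mathcal C^r,\mathcal D)$ is the product of the subcategories $\mathcal E_S$ of functors which depend only on the variables in $S$ and are reduced in each of them. The duality preserves each factor, so this is a product of Poincaré categories.

Pullback along $\mathcal C^r\to\mathcal C^S$ identifies $\mathcal E_S$ with the subdiagonal functors on $\mathcal C^S$. It is also an equivalence on $\Phi$. Indeed, (4) is a limit over the category of pairs $(X,q)$, and for each omitted variable this category has an initial object.

Now decompose the Poincaré object $F\circ\oplus$. Restriction to $\mathcal C^S\subseteq\mathcal C^r$ identifies its $S$-component with the top component for $|S|$ variables. ∎

### 3.2. Surgery cubes

The goal of this subsection is the following result.

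**Theorem 3.2.1.** *Let $F\colon\mathcal C\to\mathcal D$ be a polynomial Poincaré functor. For a Poincaré object $Y$, the class $[FY]\in\mathrm{GW}_0(\mathcal D)$ depends only on $[Y]\in\mathrm{GW}_0(\mathcal C)$.*

We need three preliminaries. The first is Dold's theorem [Do], [BGMN, §3], whose proof we recall in the form that we shall imitate.

**Lemma 3.2.2.** *If $F$ has degree $\le d$, then $[FY]\in K_0(\mathcal D)$ depends only on $[Y]\in K_0(\mathcal C)$.*

*Proof.* For a cofibre sequence $L\to Y\to Z$, the $(d+1)$-cube $S\mapsto\mathrm{cofib}(L^{\oplus S}\to Y)$ is strongly cocartesian. Its vertices other than $Y$ are $Z\oplus\Sigma L^{\oplus(|S|-1)}$. Since $F$ makes it cartesian, $[FY]$ depends only on $L$ and $Z$. Equality in $K_0(\mathcal C)$ is the equivalence relation generated by $Y\sim L\oplus Z$. ∎

Let $J=[1]\times[1]^{\mathrm{op}}$. We view $J^n$ as the poset of pairs $(S,T)$ of subsets of $\{1,\dots,n\}$, increasing in $S$ and decreasing in $T$. The involution $(S,T)^*=(T,S)$ makes it a category with forms, whose Poincaré objects are the pairs $(S,S)$. Evaluation at such a pair is thus a Poincaré functor $\mathrm{Fun}(J^n,\mathcal D)\to\mathcal D$.

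For $n=1$ we put $w=(\emptyset,\{1\})$, $y=(\emptyset,\emptyset)$ and $x=(\{1\},\{1\})$. Then $J$ is the square $w<x,y<w^*$.

**Lemma 3.2.3.** *A form functor $G\colon J\to\mathcal D$ determines a Poincaré object $\tau G$. Its underlying object is the suspension of the total fibre of $G$, and*
$$[\tau G]=[G_y]-[G_x]+\mathrm{hyp}\big([G_x]-[G_w]\big).\tag{5}$$

*Proof.* The presheaf $H_1$ of $J$ is a point on $w,x,y$ and is empty on $w^*$. So $G$ provides an identification of the pullbacks to $G_w$ of the forms on $G_y$ and $G_x$. This makes $G_w\to G_y\oplus\overline{G_x}$ a surgery datum. Let $\tau G$ be its result. Then (5) follows from (1).

The underlying object of $\tau G$ is the cofibre of a map $G_w\to G_y\times_{\mathbb DG_w}G_x$. The homotopy defining this map is obtained by applying $G$ to $H_2$ on the span $(y,y)\leftarrow(w,w)\to(x,x)$. By the Yoneda lemma, the natural equivalence $\mathbb DG_q\simeq G_{q^*}$ turns the effect of $G$ on $H_2(p,q)$ into its effect on mapping spaces,
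$$\mathrm{Map}(p,q^*)\to\mathrm{Map}(G_p,G_{q^*}).$$
The homotopy is therefore the one which makes the square $G$ commute. Hence $\tau G\simeq\mathrm{cofib}(G_w\to G_y\times_{G_{w^*}}G_x)$. ∎

**Lemma 3.2.4.** *Let $G,G'\colon J^n\to\mathcal D$ be form functors whose underlying $2n$-cubes are cartesian. Suppose that $[G_p]=[G'_p]$ in $K_0(\mathcal D)$ for all $p\in J^n$. Then*
$$\sum_S(-1)^{|S|}\big([G_{S,S}]-[G'_{S,S}]\big)=0\quad\text{in }\mathrm{GW}_0(\mathcal D).$$

*Proof.* For $n=0$ both objects are zero. For $n>0$, regard $G$ and $G'$ as form functors $J\to\mathrm{Fun}(J^{n-1},\mathcal D)$. Lemma 3.2.3 gives form functors $\tau G,\tau G'\colon J^{n-1}\to\mathcal D$. They satisfy the same hypotheses, because total fibres may be computed iteratively.

Evaluate (5) at a fixed point $s$ of $J^{n-1}$, for $G$ and for $G'$, and subtract. The hyperbolic terms cancel, leaving
$$[(\tau G)_s]-[(\tau G')_s]=\big([G_{y,s}]-[G'_{y,s}]\big)-\big([G_{x,s}]-[G'_{x,s}]\big).$$
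The inductive hypothesis finishes the proof. ∎

*Proof of Theorem 3.2.1.* Let $a\colon L\to Y$ be a surgery datum with result $Z$. We claim that $[FY]$ depends only on the object $L$ and the Poincaré object $Z$.

The claim implies the theorem. Equality in $\mathrm{GW}_0(\mathcal C)$ is the equivalence relation generated by $Z\oplus M\sim Z\oplus\mathrm{hyp}\,L$, for $L\to M$ a Lagrangian. Both sides carry a surgery datum with source $L$ and result $Z$.

To prove the claim, let $F$ have degree $\le d$ and put $n=d+1$. Regard $Y$ and $a$ as constant diagrams in the Poincaré category $\mathrm{Fun}(J^n,\mathcal C)$. Define $L_\bullet(S,T)=L^{\oplus S}$. Pulling $a$ back along the fold map $L_\bullet\to L$ gives a new surgery datum. Its result is a form functor $X\colon J^n\to\mathcal C$ with
$$X_{S,T}=\mathrm{cofib}\big(L^{\oplus S}\to\mathrm{fib}(Y\to\mathbb D(L^{\oplus T}))\big).$$
We make three observations.

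(a) For fixed $T$, the cube $X_{\bullet,T}$ is the cofibre of a map from a strongly cocartesian cube to a constant cube. It is therefore strongly cocartesian, and $FX_{\bullet,T}$ is cartesian. Hence the whole $2n$-cube $FX$ is cartesian.

(b) In $K_0(\mathcal C)$ we have $[X_{S,T}]=[Z]+(1-|S|)[L]+(1-|T|)[\mathbb DL]$. By Lemma 3.2.2, the class $[FX_{S,T}]\in K_0(\mathcal D)$ depends only on $L$, $Z$, $S$ and $T$.

(c) The Poincaré object $X_{S,S}$ is the result of surgery along $L^{\oplus S}\to L\to Y$. For $S=\emptyset$ it is $Y$. Otherwise, splitting the fold map writes this datum as the sum of $a$ and the trivial datum $L^{\oplus(|S|-1)}\to0$. So $X_{S,S}$ depends only on $L$, $Z$ and $S$.

Given a second datum $L\to Y'$ with result $Z$, form $X'$ in the same way. By (a) and (b), Lemma 3.2.4 applies to $FX$ and $FX'$. By (c), all terms with $S\neq\emptyset$ vanish. What remains is $[FY]=[FY']$. ∎

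### 3.3. Universal polynomial functors

**Proposition 3.3.1.** *For every Poincaré category $\mathcal C$ there is a polynomial Poincaré functor $\mathcal C\to\Gamma_d\mathcal C$ of degree $\le d$ which induces, for all $\mathcal D$, an equivalence of Poincaré categories*
$$\mathrm{Fun}^{\mathrm{ex}}(\Gamma_d\mathcal C,\mathcal D)\simeq\mathrm{Fun}_{\le d}(\mathcal C,\mathcal D).$$

*Proof.* We first check that $\mathrm{Cat}^{\mathrm p}$ is presentable. By Recollections 2.1.2, it is cocomplete, and the functors $\mathrm{Map}(\Delta^1,-)$ and $\mathrm{Fm}$ are corepresented by compact objects. Suppose that both invert $f$. Then $f$ is an equivalence on underlying categories, hence on bilinear parts. The fibre of $Ϙ\to f^*Ϙ'$ is then an exact functor with contractible infinite loop spaces, so it vanishes. Thus the two compact objects generate.

Let $M(\mathcal D)=\mathrm{Pn}\,\mathrm{Fun}_{\le d}(\mathcal C,\mathcal D)$. Write $\mathrm{el}(\mathcal D)\to E\mathcal D$ for the right fibration classified by $\Omega^\infty\underline Ϙ_{\mathcal D}$. A point of $M(\mathcal D)$ is a functor $\mathcal C\to\mathcal D$ with a lift of $\mathrm{el}(\mathcal C)\to E\mathcal D$ to $\mathrm{el}(\mathcal D)$. It is subject to the invertibility of a small set of maps, which expresses the degree bound and the preservation of duality.

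The constructions $\mathcal D$, $E\mathcal D$ and $\mathrm{el}(\mathcal D)$ preserve filtered colimits and limits, the last two as categories over $\mathrm{Epi}_2$. The conditions are preserved by Poincaré functors, and they are detected by the projections out of a limit. Hence $M$ preserves limits, and it preserves $\kappa$-filtered colimits for large $\kappa$. By [HTT, 5.5.2.7], it is corepresented by some $\Gamma_d\mathcal C$.

Finally, apply $\mathrm{Map}_{\mathrm{Cat}^{\mathrm p}}(\mathcal T,-)$ to the functor in the statement. By cartesian closedness, the result is the equivalence $\mathrm{Map}(\Gamma_d\mathcal C,\mathcal D')\simeq M(\mathcal D')$ for $\mathcal D'=\mathrm{Fun}^{\mathrm{ex}}(\mathcal T,\mathcal D)$. ∎

**Example 3.3.2.** The universal reduced functor of degree $\le d$ from finite spectra to an idempotent complete stable category is $X\mapsto P_d\Sigma^\infty\mathrm{Map}(\mathbb DX,-)$. It lands in the compact reduced $d$-excisive functors and is symmetric monoidal for Day convolution. By [BHK, Main Theorem], its target is symmetric monoidally equivalent to the category $\mathrm{Mack}(\mathrm{Epi}_d)^\omega$ of compact spectral Mackey functors.

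Let $\mathcal D$ be idempotent complete with $\Phi_{\mathcal D}=0$. By Example 2.2.3 and (4), reduced polynomial Poincaré functors $(\mathrm{Sp}^\omega,Ϙ^{\mathrm s})\to\mathcal D$ of degree $\le d$ are the same as Poincaré functors $(\mathrm{Mack}(\mathrm{Epi}_d)^\omega,Ϙ^{\mathrm s})\to\mathcal D$.

# Part 2. Grothendieck–Witt theory, localised

## 4. Universal equivalences

### 4.1. Recollections

**Recollections 4.1.1** (Additivity, [II, §§1, 3, 4.1]). A Poincaré functor $p\colon\mathcal D\to\mathcal E$ is a *split Poincaré–Verdier projection* if it has a fully faithful left adjoint $g$ such that $g^*Ϙ_{\mathcal D}\toϘ_{\mathcal E}$ is an equivalence. The functor $\mathrm{Hyp}$ turns split Verdier projections into such maps.

A reduced functor from $\mathrm{Cat}^{\mathrm p}$ to spaces is *additive* if it preserves pullbacks along these projections. It then preserves finite products, and so takes values in $\mathbb E_\infty$-monoids. It is *grouplike* if these monoids are. The functor $\mathcal{GW}$ is the initial grouplike additive functor under $\mathrm{Pn}$, and $\pi_0\mathcal{GW}=\mathrm{GW}_0$.

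The Poincaré category $\mathrm{Met}(\mathcal C)$ consists of arrows $L\to X$, with structure $\mathrm{fib}(Ϙ(X)\toϘ(L))$. The functor $(L\to X)\mapsto L$ is adjoint to a Poincaré functor $\mathrm{lag}\colon\mathrm{Met}(\mathcal C)\to\mathrm{Hyp}(\mathcal C)$. Every grouplike additive functor inverts $\mathrm{lag}$, and it identifies $\mathrm{met}\colon(L\to X)\mapsto X$ with $\mathrm{hyp}\circ\mathrm{lag}$.

**Recollections 4.1.2** (The Q-construction, [II, §2]). The simplicial Poincaré category $Q_\bullet\mathcal C$ has in degree $n$ the zigzags
$$X_0\leftarrow W_1\to X_1\leftarrow\cdots\leftarrow W_n\to X_n.$$
It satisfies the Segal condition. The last vertex $Q_1\mathcal C\to\mathcal C$ is a split Poincaré–Verdier projection with kernel $\mathrm{Met}(\mathcal C)$. By the additivity theorem for cobordism categories, the functors $|\mathrm{Pn}\,Q_\bullet(-)|$ and $|\iota Q_\bullet(-)|$ are additive and grouplike.

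### 4.2. A universal property

**Definition 4.2.1.** Let $\mathcal W$ be the class of *universal equivalences*, that is, of Poincaré functors inverted by every grouplike additive functor. Let $\mathcal M$ be the ordinary category whose objects are Poincaré categories, with
$$\mathcal M(\mathcal C,\mathcal D)=\mathrm{GW}_0\,\mathrm{Fun}^{\mathrm{ex}}(\mathcal C,\mathcal D).$$
Composition is that of representatives. It is well defined by Construction 3.1.2(1).

**Lemma 4.2.2.** *A Poincaré functor lies in $\mathcal W$ if and only if it is invertible in $\mathcal M$.*

*Proof.* The formula in Recollections 2.1.2(2) shows that $\mathrm{Fun}^{\mathrm{ex}}(\mathcal T,-)$ preserves pullbacks and split Poincaré–Verdier projections, and that it commutes with $\mathrm{Met}$. So $\mathcal M(\mathcal T,-)$ is $\pi_0$ of a grouplike additive functor. The Yoneda lemma gives one implication.

Conversely, let $\mathcal F$ be grouplike additive. The assignment $f\mapsto\pi_k\mathcal F(f)$ takes orthogonal sums to sums. A Lagrangian $l\to f$ in $\mathrm{Fun}^{\mathrm{ex}}(\mathcal C,\mathcal D)$ is a Poincaré functor $u\colon\mathcal C\to\mathrm{Met}(\mathcal D)$ with $f=\mathrm{met}\circ u$ and $\mathrm{hyp}\,l=\mathrm{hyp}\circ\mathrm{lag}\circ u$. Hence $\mathcal F(f)\simeq\mathcal F(\mathrm{hyp}\,l)$. So each $\pi_k\mathcal F$ factors through $\mathcal M$. ∎

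Let $Z_n\mathcal C\subseteq Q_n\mathcal C$ be the stable subcategory on which all maps $W_i\to X_i$ are invertible. This defines a simplicial subcategory, equivalent to $[n]\mapsto\mathrm{Fun}([n]^{\mathrm{op}},\mathcal C)$. Define exact functors
$$v=(X_i)_i\colon Q_n\mathcal C\to\mathcal C^{n+1},\qquad\varphi=(\mathrm{fib}(W_i\to X_i))_i\colon Q_n\mathcal C\to\mathcal C^n.$$
Let $\tilde\varphi\colon Q_n\mathcal C\to\mathrm{Hyp}(\mathcal C)^n$ be the adjoint of $\varphi$.

**Lemma 4.2.3.** *The following are universal equivalences:*
$$(X_n,\tilde\varphi)\colon Q_n\mathcal C\to\mathcal C\times\mathrm{Hyp}(\mathcal C)^n,$$
$$\mathrm{Hyp}(v,\varphi)\colon\mathrm{Hyp}\,Q_n\mathcal C\to\mathrm{Hyp}(\mathcal C)^{2n+1},\qquad\mathrm{Hyp}(v)\colon\mathrm{Hyp}\,Z_n\mathcal C\to\mathrm{Hyp}(\mathcal C)^{n+1}.$$

*Proof.* Let $p$ be a split Poincaré–Verdier projection with a Poincaré section. Grouplike additive functors send it to a split fibre sequence. So if $\rho$ restricts to a universal equivalence on the kernel of $p$, then $(p,\rho)\in\mathcal W$.

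For the first map with $n=1$, the section is the degeneracy, and $\tilde\varphi$ restricts to $\mathrm{lag}$. The Segal condition gives the case of general $n$. For the second map, $v$ is a split Verdier projection, and $\varphi$ is an equivalence on its kernel. For the third, evaluation at $X_n$ is a split Verdier projection with kernel $Z_{n-1}\mathcal C$, and we induct. ∎

The next proof uses the classical description of Grothendieck–Witt theory as the fibre of the map from the hermitian to the ordinary Q-construction; see [II, §4.1].

**Theorem 4.2.4.** *The map $c\colon\mathrm{Pn}\to\mathcal{GW}$ is initial among maps from $\mathrm{Pn}$ to space-valued functors on $\mathrm{Cat}^{\mathrm p}$ which invert $\mathcal W$.*

*Proof.* Let $\ell\colon\mathrm{Pn}\to\mathcal L$ be the initial such map. As $\mathrm{Pn}$ is corepresentable, $\mathcal L$ is the restriction of a corepresentable functor on $\mathrm{Cat}^{\mathrm p}[\mathcal W^{-1}]$.

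The class $\mathcal W$ is closed under finite products, so the adjunction between diagonal and product descends to the localisation. Hence $\mathcal L$ preserves finite products. It also inverts the shear maps of $\mathcal C\times\mathcal C$, which lie in $\mathcal W$. Therefore $\mathcal L$ lifts to connective spectra.

The unit $\mathrm{id}\to\mathrm{Hyp}$ and the degeneracies give a natural square of simplicial Poincaré categories
$$\begin{array}{ccc}\mathcal C&\longrightarrow&Q_\bullet\mathcal C\\ \downarrow&&\downarrow\\ \mathrm{Hyp}\,Z_\bullet\mathcal C&\longrightarrow&\mathrm{Hyp}\,Q_\bullet\mathcal C.\end{array}\tag{6}$$
For any space-valued functor $\mathcal F$, this yields a map, natural in $\mathcal F$,
$$u_{\mathcal F}\colon\mathcal F\longrightarrow\mathbb G\mathcal F:=|\mathcal F\,\mathrm{Hyp}\,Z_\bullet|\times_{|\mathcal F\,\mathrm{Hyp}\,Q_\bullet|}|\mathcal FQ_\bullet|.$$

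We claim that $u_{\mathcal L}$ is an equivalence. Put $A=\pi_k\mathcal L(\mathcal C)$ and $B=\pi_k\mathcal L(\mathrm{Hyp}\,\mathcal C)$. By Lemma 4.2.3, applying $\pi_k\mathcal L$ to (6) in degree $n$ gives
$$\begin{array}{ccc}A&\longrightarrow&A\oplus B^n\\ \downarrow&&\downarrow\\ B^{n+1}&\longrightarrow&B^{n+1}\oplus B^n.\end{array}$$
The horizontal maps are the summand inclusions, since $\varphi$ vanishes on $Z_n\mathcal C$. The right-hand map commutes with the projections to $B^n$, by the definition of $\tilde\varphi$. So $\mathcal L$ takes (6) to a degreewise cocartesian square of connective spectra. Its realisation is cocartesian, hence cartesian. Since $\Omega^\infty$ preserves pullbacks, and realisations of connective spectra, the claim follows.

Next, $|\iota Z_\bullet\mathcal C|$ is the classifying space of $\mathcal C^{\mathrm{op}}$, which is contractible. By Recollections 4.1.2, $\mathbb G\mathrm{Pn}$ is therefore additive and grouplike. Hence $u_{\mathrm{Pn}}\simeq t\circ c$ for some $t\colon\mathcal{GW}\to\mathbb G\mathrm{Pn}$. Put
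$$s=u_{\mathcal L}^{-1}\circ\mathbb G\ell\circ t\colon\mathcal{GW}\to\mathcal L.$$
Naturality of $u$ gives $sc\simeq\ell$. Since $\mathcal{GW}$ inverts $\mathcal W$, there is also a map $r\colon\mathcal L\to\mathcal{GW}$ with $r\ell\simeq c$. Thus $sr$ and $rs$ are endomorphisms under $\mathrm{Pn}$. By the universal properties of $\mathcal L$ and $\mathcal{GW}$, both are equivalent to the identity. ∎

## 5. Polynomial functoriality

### 5.1. The main theorem

The two halves of the paper meet in the following statement.

**Proposition 5.1.1.** *The functor $\Gamma_d$ preserves universal equivalences.*

*Proof.* Let $f\colon\mathcal C\to\mathcal C'$ lie in $\mathcal W$. By Lemma 4.2.2, there is a Poincaré functor $g$ with $[gf]=[\mathrm{id}]$ and $[fg]=[\mathrm{id}]$ in $\mathcal M$.

Let $F$ be a Poincaré object of $\mathrm{Fun}_{\le d}(\mathcal C,\mathcal D)$. Apply Theorem 3.2.1 to the polynomial Poincaré functor $F\circ-$ of Construction 3.1.2(2). It gives $[Fgf]=[F]$. The same argument applies to $fg$, so
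$$f^*\colon\mathrm{GW}_0\,\mathrm{Fun}_{\le d}(\mathcal C',\mathcal D)\longrightarrow\mathrm{GW}_0\,\mathrm{Fun}_{\le d}(\mathcal C,\mathcal D)$$
is a bijection for every $\mathcal D$. By Proposition 3.3.1, this map is $\mathcal M(\Gamma_df,\mathcal D)$. Hence $\Gamma_df$ is invertible in $\mathcal M$, and Lemma 4.2.2 applies. ∎

**Theorem 5.1.2.** *Let $\mathrm{Pn}\to\widetilde{\mathcal{GW}}$ be the initial map to a functor on $\mathrm{Cat}^{\mathrm{pp}}$ which inverts $\mathcal W$. Its restriction to $\mathrm{Cat}^{\mathrm p}$ is $\mathrm{Pn}\to\mathcal{GW}$. The space of extensions of the latter map to $\mathrm{Cat}^{\mathrm{pp}}$, with source $\mathrm{Pn}$, is contractible.*

*Proof.* Let $i\colon\mathrm{Cat}^{\mathrm p}\to\mathrm{Cat}^{\mathrm{pp}}$ be the inclusion. On either category, the functors which invert $\mathcal W$ are the local objects for the maps $\mathrm{Map}(\mathcal C',-)\to\mathrm{Map}(\mathcal C,-)$ induced by members of $\mathcal W$. By Proposition 3.3.1,
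$$i^*\mathrm{Map}_{\mathrm{Cat}^{\mathrm{pp}}}(\mathcal C,-)\simeq\operatorname*{colim}_d\mathrm{Map}_{\mathrm{Cat}^{\mathrm p}}(\Gamma_d\mathcal C,-).$$
By Proposition 5.1.1, $i^*$ thus sends the generating local equivalences to local equivalences. Since $i^*$ preserves colimits, it preserves all local equivalences. It clearly preserves local objects. Therefore $i^*\widetilde{\mathcal{GW}}$ is the localisation of $\mathrm{Pn}$, which is $\mathcal{GW}$ by Theorem 4.2.4.

Any other extension inverts $\mathcal W$, so it receives a unique map from $\widetilde{\mathcal{GW}}$ under $\mathrm{Pn}$. The space of endomorphisms of $\mathcal{GW}$ under $\mathrm{Pn}$ is contractible, so this map restricts to the identity in a unique way. It is an equivalence because $i$ is essentially surjective. ∎

This proves the Main Theorem, and we drop the tilde. Write $\mathcal K(\mathcal C^\natural)$ for the K-theory space of the idempotent completion. By [BGMN, Theorem 1.1], it is a functor on $\mathrm{Cat}^{\mathrm{pp}}$ under $\mathrm{Pn}$.

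**Corollary 5.1.3.**

1. *The assignment $F\mapsto\mathcal{GW}(F)$ induces a homomorphism*
$$\mathrm{GW}_0\,\mathrm{Fun}_{\le d}(\mathcal C,\mathcal D)\longrightarrow[\mathcal{GW}(\mathcal C),\mathcal{GW}(\mathcal D)].$$
2. *The $r$-th deviation of $\mathcal{GW}(F)$ is homotopic to $\mathcal{GW}(\mathrm{cr}_rF)$. It vanishes if $r$ exceeds the degree of $F$.*
3. *The forgetful map $\mathcal{GW}(\mathcal C)\to\mathcal K(\mathcal C^\natural)$ is natural on $\mathrm{Cat}^{\mathrm{pp}}$.*

*Proof.* The functor $\mathcal{GW}$ preserves finite products. So evaluation induces a map
$$\mathcal{GW}(\mathrm{Fun}_{\le d}(\mathcal C,\mathcal D))\times\mathcal{GW}(\mathcal C)\to\mathcal{GW}(\mathcal D).$$
A Poincaré object $F$ is a morphism out of the zero category in $\mathrm{Cat}^{\mathrm{pp}}$. Restricting along it recovers $\mathcal{GW}(F)$, which therefore depends up to homotopy only on $[F]$. Additivity follows from $F\oplus G=\oplus\circ(F,G)$. This proves part 1.

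Part 2 follows from part 1 and Proposition 3.1.3 by inclusion–exclusion. For part 3, $\mathcal K(-^\natural)$ is grouplike additive on $\mathrm{Cat}^{\mathrm p}$, so it inverts $\mathcal W$ and Theorem 5.1.2 applies. ∎

### 5.2. Application: exterior powers

For a scheme $X$, equip $\mathrm{Perf}(X)$ with one of the Poincaré structures
$$Ϙ^{\mathrm s}(M)=\hom(M\otimes M,\mathcal O_X)^{hC_2},\qquadϘ^{\mathrm{gs}}(M)=R\Gamma(X,L\Gamma^2(M^\vee)),$$
where $L\Gamma^2$ is the derived divided square. For affine $X$, the second is the genuine symmetric structure of [I, §4.2]. Both Poincaré categories are right Kan extended from affine schemes. Both restrict to ordinary symmetric bilinear forms on the category $\mathrm{Proj}(R)$ of finitely generated projective modules. We fix one of the two throughout.

**Lemma 5.2.1.** *For commutative rings $R$ and $R'$, restriction*
$$\mathrm{Fun}_{\le d}(\mathrm{Perf}(R)^r,\mathrm{Perf}(R'))\longrightarrow\mathrm{Fun}(\mathrm{Proj}(R)^r,\mathrm{Perf}(R'))$$
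*is an equivalence of Poincaré categories onto the functors of Eilenberg–Mac Lane degree $\le d$.*

*Proof.* On underlying categories this is [BGMN, Theorem 2.19]. It remains to compare the terms (4), which vanish for $Ϙ^{\mathrm s}$.

For $Ϙ^{\mathrm{gs}}$, use the duality to regard all functors as covariant. We must show that $\mathrm{nat}(N,G)$ is unchanged by restriction to projectives, where $N=\Sigma^\infty_+\Omega^\inftyϘ^{\mathrm{gs}}$ and $G$ is $d$-excisive. Restriction to connective perfect modules commutes with $P_d$, and it is an equivalence on $d$-excisive functors [BGMN, Lemma 2.20]. So it does not change $\mathrm{nat}(N,G)$.

On connective modules, $N$ is left Kan extended from projectives. This holds because $L\Gamma^2$ and $\Sigma^\infty_+\Omega^\infty$ preserve sifted colimits of connective objects. ∎

**Construction 5.2.2.** Let $k$ be $\mathbb Z$ or $\mathbb F_2$. Let $\mathcal P$ be the exact category of strict polynomial functors over $k$ in $r$ variables, of degree $\le d$, with finitely generated projective values. It has the duality $M^\sharp(V)=M(V^\vee)^\vee$. Evaluation is a form functor $\mathcal P\times\mathrm{Proj}(R)^r\to\mathrm{Proj}(R)$, natural in the $k$-algebra $R$.

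Spaces of natural transformations are ends of mapping spaces. So by Lemma 5.2.1, evaluation extends uniquely to a natural form functor $\mathcal P\times\mathrm{Perf}(R)^r\to\mathrm{Perf}(R)$ of degree $\le d$ in the second argument. Taking limits, we obtain for each $k$-scheme $X$ a form functor
$$\mathcal P\longrightarrow\mathrm{Fun}_{\le d}(\mathrm{Perf}(X)^r,\mathrm{Perf}(X)).$$
It sends exact sequences to fibre sequences, as one checks on projective modules. By uniqueness, it respects orthogonal sums and composition. Each Poincaré object $M$ of $\mathcal P$ thus induces a map $\mathcal{GW}(X)^r\to\mathcal{GW}(X)$, natural in $X$. We let $\lambda^k$ and the product be the maps induced by $\Lambda^k$ and $\otimes$.

Relations arise as follows. Let $M,M'$ be Poincaré objects of $\mathcal P$. Suppose that their forms agree along a span $M\leftarrow N\to M'$, and that the resulting sequence $0\to N\to M\oplus M'\to N^\sharp\to0$ is exact. These data define a form functor $J\to\mathcal P$ whose image is cartesian. So (5) gives
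$$[M]-[M']=\mathrm{hyp}\big([N]-[M']\big)\tag{7}$$
in $\mathrm{GW}_0\,\mathrm{Fun}_{\le d}(\mathrm{Perf}(X)^r,\mathrm{Perf}(X))$.

The next lemma follows the pattern of [Zi] and [FH, §3], but works over $\mathbb Z$.

**Lemma 5.2.3.** *Let $k=\mathbb Z$. Let $M,M'$ be built from the variables and the unit by orthogonal sums, tensor products and exterior powers. If they have the same character, then they induce homotopic maps $\mathcal{GW}(X)^r\to\mathcal{GW}(X)$.*

*Proof.* We first show that $M_{\mathbb Q}$ and $M'_{\mathbb Q}$ are isometric. Evaluate all functors on copies of $\mathbb Q^d$ with the standard form. Diagonal matrices act self-adjointly, so distinct weight spaces are orthogonal.

Over $\mathbb Q$ the category is semisimple, and its simple objects $S_\mu$ are absolutely simple and self-dual. Normalise the form on $S_\mu$ to be $\langle1\rangle$ on the highest weight line; it is then symmetric. We obtain an orthogonal decomposition $M_{\mathbb Q}\cong\bigoplus_\mu S_\mu\otimes V_\mu$, where the $V_\mu$ are symmetric bilinear spaces.

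The $\mu$-weight space of $M_{\mathbb Q}$ is the orthogonal sum of $V_\mu$ and of terms determined by the $V_\nu$ with $\nu>\mu$. By descending induction and Witt cancellation, the isometry classes of the weight spaces determine $M_{\mathbb Q}$. Now both $M$ and $M'$ have orthonormal bases of weight vectors, with the same multiplicities. So they are isometric over $\mathbb Q$.

Use such an isometry to regard them as two unimodular lattices in one rational functor, and put $N=M\cap M'$. Then $N^\sharp=M+M'$, so (7) applies.

Finally, $[N]=[M']$ in $K_0(\mathcal P)$, by Serre's argument [Se]. Indeed, by the resolution theorem, $K_0(\mathcal P)$ is the Grothendieck group of all finitely generated modules over an integral Schur algebra, and $M'/N$ is a finite module. By highest weight theory, the class of a simple module killed by $p$ is an integral combination of classes $[L/pL]$ with $L$ a lattice. Each of these is $[L]-[L]=0$.

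Thus (7) gives $[M]=[M']$, and Corollary 5.1.3(1) concludes. ∎

**Theorem 5.2.4.** *For every scheme $X$ and every space $T$, the operations of Construction 5.2.2 make $[T,\mathcal{GW}(X)]$ a λ-ring. For $n\ge1$ and $k\geq 1$, the map $\lambda^k$ is additive on $\mathrm{GW}_n(X)$, and the Adams operations there are $\psi^k=(-1)^{k-1}k\lambda^k$.*

*Proof.* Consider any axiom for a λ-ring, including the ring axioms and the formulas for $\lambda^k(xy)$ and $\lambda^k(\lambda^lx)$. Move the terms with negative coefficients to the other side. The axiom then compares two expressions as in Lemma 5.2.3. Their characters agree because symmetric polynomials form a λ-ring. So the axiom holds.

The maps $\lambda^k$ are pointed, hence additive on $\pi_n$. The product $\mathcal{GW}(X)^2\to\mathcal{GW}(X)$ is null on both axes, so it induces zero on $\pi_n$. Newton's formula now reduces to the stated one. ∎

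### 5.3. Application: the homotopy limit problem for perfect schemes

Hiller [Hi] and Kratzer [Kr] showed that the higher K-groups of a perfect $\mathbb F_p$-algebra are uniquely $p$-divisible, by comparing Frobenius with $\psi^p$. We can now run their argument with forms.

**Proposition 5.3.1.** *For an $\mathbb F_2$-scheme $X$, Frobenius acts on $\mathcal{GW}(X)$ by $\psi^2(x)=x^2-2\lambda^2(x)$, up to homotopy.*

*Proof.* Work in $\mathcal P$ over $\mathbb F_2$. Let $T^2$ be the tensor square and $I^{(1)}$ the Frobenius twist. By the uniqueness in Construction 5.2.2, $I^{(1)}$ induces pullback along Frobenius.

Consider the span $T^2\leftarrow\Gamma^2\to I^{(1)}$, whose second map sends $v\otimes v$ to $v^{(1)}$ and has kernel $\Lambda^2$. Both forms pull back to $(v\otimes v,w\otimes w)\mapsto b(v,w)^2$. The sequence
$$0\to\Gamma^2\to T^2\oplus I^{(1)}\to(\Gamma^2)^\sharp\to0$$
is exact by a rank count. So (7) gives $[T^2]-[I^{(1)}]=\mathrm{hyp}[\Lambda^2]$.

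In characteristic 2 the diagonal is a Lagrangian of $\Lambda^2\oplus\Lambda^2$. So (7) also gives $2[\Lambda^2]=\mathrm{hyp}[\Lambda^2]$. Now apply Corollary 5.1.3(1). ∎

Below, $\mathrm{GW}^{\mathrm s}$ and $L^{\mathrm s}$ denote spectra, and $K$ is the connective K-theory spectrum.

**Theorem 5.3.2.** *Let $X$ be a perfect $\mathbb F_2$-scheme. The groups $\mathrm{GW}_n^{\mathrm s}(X)$ and $\mathrm{GW}_n^{\mathrm{gs}}(X)$ are uniquely 2-divisible for $n\ge1$. Moreover,*
$$\mathrm{GW}^{\mathrm s}(X)\xrightarrow{\ \simeq\ }K(X)^{hC_2}\qquad\text{and}\qquad L^{\mathrm s}_n(X)\cong\widehat H^{-n}(C_2;K_0(X))\quad\text{for all }n\in\mathbb Z.$$

*Proof.* For $n\ge1$, Proposition 5.3.1 and Theorem 5.2.4 show that Frobenius acts on $\mathrm{GW}_n(X)$ by $-2\lambda^2$. Frobenius is invertible and $\lambda^2$ is additive, so multiplication by 2 is invertible. The same argument, using [BGMN], applies to $K_n(X)$.

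Thus 2 is invertible on $\tau_{\ge1}K(X)$. It follows that $\pi_nK(X)^{hC_2}$ is uniquely 2-divisible for $n\ge1$, and that $K(X)^{tC_2}\simeq K_0(X)^{tC_2}$.

Let $\mathcal N$ be the fibre of $\mathrm{GW}^{\mathrm s}(X)\to K(X)^{hC_2}$. We have just seen that $\pi_n\mathcal N$ is uniquely 2-divisible for $n\ge1$. By the fundamental square of [II, §4], $\mathcal N$ is also the fibre of $L^{\mathrm s}(X)\to K(X)^{tC_2}$.

As a functor of the Poincaré category, this fibre is additive and bordism invariant. It therefore turns shifts of $Ϙ$ into suspensions [II, §3.5]. The double shift of complexes identifies $Ϙ^{\mathrm s}$ with its fourfold shift [I, §3.5]. Hence $\pi_*\mathcal N$ is 4-periodic, and so it is uniquely 2-divisible in all degrees.

On the other hand, $L^{\mathrm s}_*(X)$ is killed by 2. Indeed, the inverse of $[M,q]$ is $[M,-q]$, and $\pi_*Ϙ^{\mathrm s}(M)$ is an $\mathbb F_2$-vector space. The Tate cohomology of $C_2$ is killed by 2 as well. So $\pi_*\mathcal N$ is killed by 4. Hence $\mathcal N=0$, which gives both assertions. ∎
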